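# A complete set of identities for hypergeometric multisums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis raised the problem of finding a complete set of identities among multisums of balanced hypergeometric terms, in analogy with the period conjecture of Kontsevich and Zagier. We prove that two rules of summation suffice: shifting a summation variable, and adding a summation variable that takes only the value zero. Equivalently, the summand of a vanishing multisum telescopes once enough variables have been added. The result holds for all terminating proper hypergeometric multisums, balanced or not, with arbitrary complex parameters and any number of free variables. The proof uses tropical compactifications and the decomposition theorem for holonomic $D$-modules.

**Contents.** 1. Introduction. 2. Formal multisums. 3. Formal multisums and algebraic series. 4. Formal multisums and $D$-modules. 5. A vanishing theorem. 6. Proof of Theorems 1 and 2.

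## 1. Introduction

### 1.1. The problem

A hypergeometric term $F(n,k)$, with finite support in $k\in\mathbb Z^r$ for each $n$, defines a sequence
$$a_n=\sum_{k\in\mathbb Z^r}F(n,k).$$
Very different terms can define the same sequence. We wish to describe all the ways in which this happens.

Garoufalidis raised this problem for balanced terms in [Ga, Rem. 1.8] and pointed to its connection with periods. Kontsevich and Zagier conjecture that every equality of periods follows from additivity, change of variables and Stokes' formula [KZ]. We prove the corresponding statement for multisums, with telescoping in the role of Stokes' formula.

### 1.2. Proofs by recurrences

The method of Wilf and Zeilberger [WZ2, PWZ] proves an identity in three steps. It finds a common recurrence for the two sides, compares initial values, and applies induction on $n$. For binomial sums, Bostan, Lairez and Salvy [BLS] gave a decision procedure based on differential equations for the generating series.

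These methods test a given identity, but they do not produce generators for the space of all identities. Their telescoping step shows that a recurrence operator applied to the summand is a sum of differences. It does not show this for the summand itself.

### 1.3. Proofs by telescoping

When the recurrence has order one, as for the WZ pairs of [WZ1, Ze], the induction can be replaced by a further summation. Write $[\,\cdot\,]$ for the indicator of a condition and $\Delta$ for a forward difference.

**Example 1.1.** Consider $\sum_k\binom nk=2^n$ for $n\ge0$. The term $\binom nk$ has no hypergeometric antidifference in $k$. With one more variable $l$, Pascal's rule gives
$$\Big(\tbinom nk-2^n[k=0]\Big)[l=0]=\Delta_kG_1+\Delta_lG_2,$$
where
$$G_1=-[0\le l<n]\,2^l\tbinom{n-l-1}{k-1},\qquad G_2=[1\le l\le n]\Big(2^l\tbinom{n-l}{k}-2^n[k=0]\Big).$$
Summing over $k$ and $l$ proves the identity for all $n$ at once.

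The factor $2^l$ is an integrating factor for the recurrence. Recurrences of higher order usually have no hypergeometric integrating factor. An example is the recurrence satisfied by both sides of the Apéry–Schmidt–Strehl identity [St]
$$\sum_k\binom nk^2\binom{n+k}k^2=\sum_{k,j}\binom nk\binom{n+k}k\binom kj^3 .$$
We will show that a certificate as in Example 1.1 nevertheless always exists.

### 1.4. Hypergeometric terms

Fix an algebraically closed field $K\subset\mathbb C$, for instance $\overline{\mathbb Q}$ or $\mathbb C$. All affine forms have integer coefficients. A *polyhedral set* is a Boolean combination of sets $\{A\ge0\}$ with $A$ affine. Let $\mathcal P_m$ be the $K$-algebra of functions on $\mathbb Z^m$ generated by $A$, $c^A$ and $[A\ge0]$, for affine forms $A$ and $c\in K^*$.

We treat factorials as symbols, so that all identities used about them are listed.

**Definition 1.2.** The algebra $\mathcal T_m$ of *terms* is the commutative $\mathcal P_m$-algebra generated by invertible symbols $(a)_A$, where $a\in K\setminus\{0,-1,-2,\dots\}$ and $A$ is affine, subject to
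$$[A\le0]\big((a)_A-1\big)=0,\quad [A\ge0]\big((a)_{A+1}-(a+A)(a)_A\big)=0,\quad [A=B]\big((a)_A-(a)_B\big)=0. \tag{1}$$
We write $A!=(1)_A$. A term is *balanced* if it is a $\mathcal P_m$-linear combination of products
$$\prod_j[A_j\ge0]\,A_j!^{\epsilon_j},\qquad \epsilon_j=\pm1,\quad \sum_j\epsilon_jA_j\ \text{ constant}. \tag{2}$$
A term $F(n,k)$ on $\mathbb Z^m\times\mathbb Z^r$ is *summable* if $F=[\,|k|\le c(1+|n|)\,]F$ for some integer $c$. Here $|\cdot|$ is the maximum norm.

A term defines a function, with $(a)_A$ read as the rising factorial for $A\ge0$ and as $1$ for $A\le0$. Terms include the proper hypergeometric terms of [WZ2] restricted to polyhedral sets. Negative indices are covered by $\Gamma(a-s)/\Gamma(a)=(-1)^s/(1-a)_s$. The balanced terms of [Ga], whose Newton polytopes are compact, are summable balanced terms in our sense.

### 1.5. The results

**Theorem 1.** *Let $F(n,k)$ be a summable term on $\mathbb Z^m\times\mathbb Z^r$ such that $\sum_kF(n,k)=0$ for all $n\in\mathbb Z^m$. Then there are $s\ge r$ and summable terms $G_1,\dots,G_s$ on $\mathbb Z^m\times\mathbb Z^s$ such that*
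$$F(n,k_1,\dots,k_r)\,[k_{r+1}=\dots=k_s=0]=\sum_{i=1}^s\Delta_{k_i}G_i\quad\text{in }\mathcal T_{m+s}. \tag{3}$$

**Theorem 2.** *If moreover $F$ is balanced, then $G_1,\dots,G_s$ can be chosen balanced.*

Applying these to the difference of two summands solves the problem of Section 1.1.

**Corollary 1.3.** *Two multisums define the same sequence if and only if one can be transformed into the other using linearity, the relations (1), and the rules*
$$\sum_kF(n,k)=\sum_kF(n,k_1,\dots,k_i+1,\dots,k_r),\qquad \sum_kF(n,k)=\sum_{k,l}F(n,k)[l=0].$$
*If both are balanced, the transformation can be carried out within balanced multisums.*

Products and derivatives of generating series of multisums are again such series. So the same rules account for all algebraic and differential relations among these series over $K[z]$.

Our proof gives no bound on $s$. It does not cover non-terminating sums, or the $q$-hypergeometric sums of knot theory.

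### 1.6. Relation with periods

The closest earlier result is Ayoub's relative version of the Kontsevich–Zagier conjecture [Ay1, Ay2], which inspired the form of Theorem 1. He proves by motivic methods that the relations among integrals of algebraic Laurent series in one parameter come from Stokes' formula, once extra integration variables are allowed.

It may be possible to derive the case $m=1$ of Theorem 2 from [Ay2] together with Section 3 below. We do not use Ayoub's results. The generating series in Theorem 1 can have several variables, irrational exponents, irregular singularities and zero radius of convergence, and in general they are not periods of algebraic integrands.

### 1.7. Plan of the proof

In Section 2 we define formal multisums by imposing the two rules. We must show that the kernel $\mathcal N$ of their evaluation is zero. This kernel is a $D$-module on a torus, and Euler operators act invertibly on its parts supported near pointed cones.

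In Section 3 we show that algebraic changes of coordinates act on formal multisums.

In Section 4 we show that every formal multisum generates a holonomic module of geometric origin.

In Section 5 we prove that such modules have no cohomology with coefficients in $\mathcal N$. Near each boundary stratum of a tropical compactification, a change of coordinates reduces this to the invertibility of an Euler operator. Section 6 concludes the proof.

## 2. Formal multisums

We prove Theorems 1 and 2 together, and refer to them as the *general case* and the *balanced case*. In the balanced case "term" always means "balanced term". Statements marked "general case" are not needed for Theorem 2.

### 2.1. The rules of summation

**Definition 2.1.** Let $\mathcal M_{m,r}$ be the space of summable terms on $\mathbb Z^m\times\mathbb Z^r$, modulo the differences $\Delta_{k_i}G$ of summable terms. The space of *formal multisums* is $\mathcal M_m=\varinjlim_r\mathcal M_{m,r}$, with transition maps $F\mapsto F\cdot[k_{r+1}=0]$. Summation over $k$ defines a map $\mathrm{ev}$ from $\mathcal M_m$ to functions on $\mathbb Z^m$. We denote its kernel by $\mathcal N_m$.

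Theorems 1 and 2 say that $\mathcal N_m=0$.

The last relation in (1) has a consequence that we use freely. If two affine substitutions agree on a polyhedral set $P$, their effects on any term agree after multiplication by the indicator $1_P$. Put $\chi(j,A)=[j\ge0]-[j\ge A]$.

**Lemma 2.2.** *Let $U\in GL_r(\mathbb Z)$ and let $B:\mathbb Z^m\to\mathbb Z^r$ be affine. Then $F(n,k)$ and $F(n,Uk+B(n))$ have the same class in $\mathcal M_m$.*

*Proof.* Let $A$ be an affine form in $n,k_2,\dots,k_r$, and display only the variable $k_1$. The terms $H(k_1,j)=\chi(j,A)F(k_1+j)$ and $H'(k_1,j)=\chi(j,A)F(k_1+A)$ are summable, and
$$H(k_1,j)-H(k_1+1,j-1)=F(k_1)[j=0]-F(k_1+A)[j=A],$$
$$H'(k_1,j)-H'(k_1,j-1)=F(k_1+A)\big([j=0]-[j=A]\big).$$
So $F(k_1)$ and $F(k_1+A)$ have the same class. The same holds for each $k_i$, and these shears generate all the substitutions with $\det U=1$. If $\det U=-1$, add a variable $l$ with the factor $[l=0]$ and also change its sign. ∎

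Three operations are therefore well defined on formal multisums.

* *Affine substitution* in the free variables $n$.
* *The pointwise product* $(\sum_kF)(\sum_lG)=\sum_{k,l}FG$. It makes $\mathcal M_m$ a commutative algebra over the terms in $n$, with ideal $\mathcal N_m$. We say that $f$ is *supported* on a polyhedral set $P$ if $1_Pf=f$.
* *Summation over free variables.* Suppose that $f(n,j)$ is represented by $F(n,j,k)$ and supported on $P=\{|j|\le c(1+|n|)\}$. Then $\sum_jf$ is the class of $1_PF$, with summation variables $(j,k)$. It is independent of $F$ because $1_P$ does not involve $k$. It is unchanged on increasing $c$ because $1_PF$ also represents $f$.

By Lemma 2.2 these operations obey the usual rules for finite sums. Sums can be interchanged and reindexed, they commute with substitution in the remaining variables, and factors independent of $j$ move through $\sum_j$. Also $\sum_j[j=A(n)]f(n,j)=f(n,A(n))$. We call a computation that uses only these rules a *rearrangement*.

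**Lemma 2.3.** (a) *If $f\in\mathcal N_m$ and $P$ is finite, then $1_Pf=0$.*

(b) *If $f(n,j+1)=f(n,j)$ in $\mathcal M_{m+1}$, then $f(n,j)=f(n,0)$.*

*Proof.* By (1), a summable term without free variables is a $K$-linear combination of indicators of points. Hence $\mathcal M_0=K$, and $[n=n_0]f=[n=n_0]\cdot\mathrm{ev}(f)(n_0)$. This gives (a). Part (b) is the rearrangement
$$f(n,j)-f(n,0)=\sum_i\chi(i,j)\big(f(n,i+1)-f(n,i)\big).\qquad∎$$

### 2.2. Series supported near a cone

We now write $f\in\mathcal M_m$ as a series $\sum_ef(e)x^e$. Let $x^u$ act by $f(e)\mapsto f(e-u)$, and let $\theta_i=x_i\partial/\partial x_i$ act by $f(e)\mapsto e_if(e)$. Then $\mathcal M_m$ and $\mathcal N_m$ are modules over the ring $D$ of differential operators on the torus $T=\mathbb G_m^m$. For a linear form $v$ put $\theta_v=\sum v_i\theta_i$. Put $df=\sum_i\theta_if\,d\log x_i$.

A *cone* is a closed convex rational polyhedral cone. It is *pointed* if it contains no line. For a cone $C\subset\mathbb R^m$, let $\mathcal M_C$ consist of the formal multisums supported on a polyhedral set within bounded distance of $C$. Put $\mathcal N_C=\mathcal M_C\cap\mathcal N_m$. Both are $D$-modules.

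For every cone $C$ and lattice vector $e$, there is an exact sequence
$$0\to\mathcal N_C\to\mathcal N_{C+\mathbb R_+e}\oplus\mathcal N_{C+\mathbb R_-e}\to\mathcal N_{C+\mathbb Re}\to0. \tag{4}$$
Indeed, the two middle cones have union $C+\mathbb Re$ and intersection $C$. Surjectivity follows by cutting supports. Exactness in the middle holds because bounded neighbourhoods of two polyhedral cones intersect within a bounded neighbourhood of their intersection.

Let $C$ be pointed. The Cauchy product $(fg)(e)=\sum_{e'}f(e')g(e-e')$ is then defined on $\mathcal M_C$. By rearrangement, $\mathcal M_C$ is a commutative $K[x^{\pm1}]$-algebra with derivations $\theta_i$ and ideal $\mathcal N_C$. The elements supported on $C$ itself form a subring $R_C$.

Products of series will always be Cauchy products. The same definitions apply to *families* of series, meaning formal multisums with further free variables, for which the support condition is uniform in those variables.

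**Lemma 2.4.** *Let $v$ be an integral linear form that is positive on $C\setminus0$.*

(a) *The operator $\theta_v+a$ is bijective on $\mathcal N_C$. Here $a\in K$ in the general case, and $a=0$ in the balanced case.*

(b) *(General case.) Let $u\in C\setminus 0$ be a lattice vector, $z=x^u$ and $b=v(u)$. Then $\theta_v+a-bz^{-1}$ is bijective on $\mathcal N_C$.*

*Proof.* By Lemma 2.3(a), every element of $\mathcal N_C$ is supported on $\{v(e)\ge N\}$ for every $N$. Fix a large $N$.

(a) On the set $\{s\ge N\}$, the inverse of $s+a$ is the term $(a+N)_{s-N}/(a+N)_{s-N+1}$. For $a=0$ it is also the balanced term $(s-1)!/s!$. Take $s=v(e)$.

(b) The operator equals $-bz^{-1}(1-Q)$, where $Q=z(\theta_v+a)/b$. Put $\beta_i=N+(i+a)/b$ and
$$\kappa(s,j)=[j\ge0]\sum_{i=0}^{b-1}\sum_l[l\ge0]\,[s=b(N+l)+i]\,\frac{(\beta_i)_{l+j}}{(\beta_i)_l}.$$
This is a formal version of $((s+a)/b)_j$. For $s\ge bN$ and $j\ge0$ it satisfies
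$$\kappa(s,0)=1,\qquad \kappa(s,j+1)=\Big(\frac{s+a}b+j\Big)\kappa(s,j)=\frac{s+a}b\,\kappa(s+b,j).$$
The last two equalities follow from (1) and a shift of $l$. The first follows from Lemma 2.3(b), since a shift of $l$ shows that $\sum_l[0\le s-bl<b]$ is invariant under $s\mapsto s+1$.

For $f\in\mathcal N_C$, the family $f_j=z^j\kappa(\theta_v,j)f$ therefore satisfies $f_0=f$ and $f_{j+1}=Qf_j=(Qf)_j$ for $j\ge0$. On the support of $f_j(e)$ we have $0\le j\le c(1+|e|)$ for some $c$. So $f\mapsto\sum_jf_j$ is defined, and it is a two-sided inverse of $1-Q$. ∎

## 3. Formal multisums and algebraic series

All cones in this section are pointed. Let $P_C=K[C\cap\mathbb Z^m]\subset R_C$, and let $\mathfrak m$ be its ideal spanned by the nonconstant monomials. Write $K[[C]]$ for the completion of $P_C$ at $\mathfrak m$, and $H_C\subset K[[C]]$ for its henselization. We refer to [Ra] for henselizations.

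### 3.1. Substitution

We say that a unit $\gamma\in R_C$ *has powers* if there is a family $\Gamma(j)$, $j\in\mathbb Z$, supported on $\mathbb Z\times C$, with $\Gamma(0)=1$ and $\Gamma(j+1)=\gamma\Gamma(j)$. Nonzero constants have powers.

Let $\Gamma'$ be a second such family. Each of
$$\Gamma'(i+j)\Gamma(-j),\qquad \Gamma(-j)\,d\Gamma(j)-j\,d\log\gamma$$
is invariant under $j\mapsto j+1$. By Lemma 2.3(b), $\Gamma$ is unique, $\Gamma(i+j)=\Gamma(i)\Gamma(j)$, and $d\Gamma(j)=j\Gamma(j)\,d\log\gamma$. We write $\gamma^j=\Gamma(j)$, and $\gamma^e=\prod\gamma_i^{e_i}$ for tuples.

**Lemma 3.1.** *Let $C'\subset\mathbb R^p$ be a cone, and let $\lambda:\mathbb Z^p\to\mathbb Z^m$ be linear with $\lambda(C'\setminus0)\subset C\setminus0$. Suppose that $\gamma_1,\dots,\gamma_p\in R_C$ have powers. Then*
$$\Phi\Big(\sum_ef(e)t^e\Big)=\sum_ef(e)\,x^{\lambda e}\gamma^e$$
*is a ring homomorphism $\mathcal M_{C'}\to\mathcal M_C$. It maps $R_{C'}$ to $R_C$, commutes with evaluation, and satisfies $d\Phi(f)=\sum_i\Phi(\theta_if)\,d\log\Phi(t_i)$. The same holds for families.*

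*Proof.* The coefficient of $x^n$ is $\sum_ef(e)\cdot(\gamma^e)(n-\lambda e)$. Choose $v$ positive on $C\setminus0$. On the support of the summand we have $v(n)\ge v(\lambda e)\ge c_1|e|-c_2$ with $c_1>0$, so the sum is defined. The assertions follow by rearrangement from the formulas for $\gamma^{i+j}$ and $d\gamma^j$. ∎

**Lemma 3.2.** *If $q\in\mathfrak m$, then $1-q$ is a unit of $R_C$, and $dq/(1-q)=dh$ for some $h\in R_C$.*

*Proof.* By Lemma 3.1 with constant $\gamma_i$, we may assume that $q=t_1+\dots+t_p$. Let $\sigma=e_1+\dots+e_p$, and define balanced terms by
$$g(e)=[e\ge0]\frac{\sigma!}{\prod e_i!},\qquad h(e)=[e\ge0][\sigma\ge1]\frac{(\sigma-1)!}{\prod e_i!}.$$
The relations (1) give $\theta_ih=t_ig$ and $\sum_i\theta_ih=g-1$. Hence $(1-q)g=1$ and $dh=g\,dq$. ∎

### 3.2. Lifting algebraic series

The next proof uses the classical residue formula for a root of a polynomial, as in [Fu]. We have to check that it works formally.

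**Proposition 3.3.** (a) *Let $E$ be $H_C$ or an étale $P_C$-algebra. Two ring homomorphisms $E\to R_{C'}$ are equal if they agree on $P_C$ and agree after evaluation.*

(b) *There is a unique $P_C$-algebra homomorphism $\iota:H_C\to R_C$ such that $\mathrm{ev}\circ\iota$ is the inclusion. It commutes with $d$.*

(c) *If $\gamma$ is a unit of $H_C$, then $\iota(\gamma)$ has powers.*

*Proof.* (a) Since $H_C$ is a filtered colimit of étale algebras, we may take $E$ étale. The kernel of $E\otimes_{P_C}E\to E$ is generated by an idempotent. Its image under the pair of homomorphisms is an idempotent in $\mathcal N_{C'}$. Derivations kill idempotents, so this image is zero by Lemma 2.4(a).

(b) By (a) and the local structure of étale algebras, it suffices to construct $\iota$ on $E=(P_C[u]/(F))[1/G]$. Here $F,G\in P_C[u]$, and at the origin $F=0$, $\partial_uF=1$ and $G\ne0$.

Write $F=u(1-q)$. Each exponent $(e,j)$ of $q$ satisfies either $e\in C\setminus0$ and $j\ge-1$, or $e=0$ and $j\ge1$. If $v$ is integral and positive on $C\setminus0$, then $2v(e)+j>0$ for all these exponents. So together with $C\times\mathbb R_+$ they generate a pointed cone, over which $F$ is invertible by Lemma 3.2. Define
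$$\rho:R_{C\times\mathbb R_+}\to R_C,\qquad \rho(f)=\text{the coefficient of }u^{-1}\text{ in }f\,\partial_uF/F.$$
This map is $R_C$-linear and kills the multiples of $F$. By Lemma 3.2, $\partial_uF/F=1/u-\partial_uh$ for some $h$, so $\rho(1)=1$.

We claim that $f-\rho(f)$ is a multiple of $F$. Take a second variable $w$, and let $f_i$ be the coefficient of $u^i$ in $f$. By rearrangement,
$$f(u)-f(w)=(u-w)\sum_{i,j\ge0}f_{i+j+1}u^iw^j.$$
The polynomial $(F(u)-F(w))/(u-w)$ has constant term $1$, so it is a unit by Lemma 3.2. Hence $f(u)-f(w)=(F(u)-F(w))g$ with $g\in R_{C\times\mathbb R_+^2}$. Applying $\rho$ in the variable $w$ proves the claim.

It follows that $\rho(ff')=\rho(\rho(f)f')=\rho(f)\rho(f')$. Since $G$ is a unit of $R_{C\times\mathbb R_+}$, the map $\rho$ induces a homomorphism $E\to R_C$. The series $\mathrm{ev}\,\rho(u)$ is a root of $F$. Its constant term is zero, because $u-c$ is a unit for every $c\in K^*$. So this homomorphism is the required lift.

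Finally, $\theta_i\iota-\iota\theta_i$ is a derivation that vanishes on $P_C$. By étaleness it vanishes on $H_C$.

(c) Apply (b) for the cone $C\times\mathbb R_+$ to the elements $1/(1-u\gamma^{\pm1})$. By (a), this lift extends the lift for $C$. The coefficients of $u^j$ form families $\Gamma_\pm(j)$, supported on $j\ge0$, with
$$\Gamma_\pm(j)-\iota(\gamma)^{\pm1}\Gamma_\pm(j-1)=[j=0].$$
Take $\Gamma(j)=\Gamma_+(j)+\Gamma_-(-j)-[j=0]$. ∎

From now on we regard $H_C$ as a subring of $R_C$. By (a), this is compatible with enlarging $C$.

**Corollary 3.4.** (a) *Let $\gamma_i,\gamma_i'\in1+\mathfrak mH_C$. Suppose that $x_i\mapsto x_i\gamma_i$ and $x_i\mapsto x_i\gamma_i'$ are mutually inverse substitutions of ordinary series. Then they define mutually inverse automorphisms $\Phi,\Phi'$ of $\mathcal M_C$, which preserve $\mathcal N_C$ and satisfy the chain rule.*

(b) *(General case.) If $h\in\mathfrak mH_C$ and $a\in K$, then each of $dh$ and $a\,d\log(1-h)$ is the logarithmic differential of a unit of $R_C$.*

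*Proof.* (a) The maps exist by Lemma 3.1 and Proposition 3.3(c). Ordinary substitution preserves $H_C$, by the universal property of henselization. By Proposition 3.3(a) it agrees there with $\Phi$. Hence $\gamma_i\Phi(\gamma_i')=1$ in $R_C$. By uniqueness of powers, $\gamma^e\Phi(\gamma'^e)=1$ as a family. Therefore
$$\Phi\Phi'(f)=\sum_ef(e)x^e\gamma^e\Phi(\gamma'^e)=f.$$
The other composition is treated in the same way.

(b) Every element of the local ring $H_C$ is a sum of units. So $h=\sum_ix^{u_i}\gamma_i$, with $u_i\in C\setminus0$ and units $\gamma_i$. Substitute $t_i\mapsto x^{u_i}\gamma_i$ in
$$\sum_{e\ge0}\frac{t^e}{\prod e_i!}\qquad\text{and}\qquad\sum_{e\ge0}\frac{(-a)_{e_1+\dots+e_p}}{\prod e_i!}\,t^e .$$
If $a\in\mathbb Z$, use $(1-h)^a$ in place of the second series. By (1) and the chain rule, we obtain $g$ with constant term $1$ and $dg=g\eta$, where $\eta$ is the given form. Let $g'$ be the corresponding solution for $-\eta$. Then $gg'-1$ lies in $\mathcal N_C$ and is killed by $d$. So $gg'=1$ by Lemma 2.4(a). ∎

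## 4. Formal multisums and $D$-modules

### 4.1. Geometric complexes

We use the standard operations on algebraic $D$-modules [HTT, Ch. 1–3], and we ignore shifts of complexes.

In the general case, a rank one connection $L$ on a smooth variety $X$ is *elementary* if Zariski locally it has the form
$$\Big(\mathcal O,\ d+dW+\sum_j\alpha_j\,d\log g_j\Big), \tag{5}$$
with $W$ regular, $g_j$ invertible and $\alpha_j\in K$. In the balanced case only the trivial connection is elementary.

**Definition 4.1.** The *geometric complexes* on a torus $T$ form the smallest full triangulated subcategory of holonomic complexes that is closed under direct summands and contains $\varphi_+L$ for every morphism $\varphi:X\to T$ and every elementary $L$ on $X$.

For a smooth closed subvariety $i:Z\to X$ with open complement $j:U\to X$, the Gysin triangle relates $i_+(L|_Z)$, $L$ and $j_+(L|_U)$. So a generator $\varphi_+L$ may be replaced by its restrictions to the pieces of any smooth stratification of $X$.

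Geometric complexes are stable under external products and under direct images by homomorphisms of tori, since the generators are. They are stable under localization at $x_m-1$ for the same reason. By the localization triangle, they are therefore stable under derived restriction to the subtorus $x_m=1$.

We need Mochizuki's decomposition theorem [Mo, Ch. 19]:

> *The direct image of a semisimple holonomic $D$-module under a projective morphism of smooth quasi-projective varieties is a direct sum of shifts of simple holonomic modules.*

It is proved over $\mathbb C$. It descends to $K$ because morphisms of holonomic complexes commute with extension of scalars. In the balanced case we use it only for structure sheaves, where it is the classical decomposition theorem.

**Proposition 4.2.** *A holonomic complex is geometric if and only if all composition factors of its cohomology modules are geometric. The dual of a geometric complex is geometric.*

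*Proof.* By stratification, it is enough to consider generators with $X$ affine and connected, and with $L$ globally of the form (5). Choose a smooth variety $\bar X\supset X$, projective over $T$, with simple normal crossing boundary, such that $W$ extends to a morphism $\bar X\to\mathbb P^1$.

Call a boundary component *removable* if $W$ has no pole along it and the residue of $\sum\alpha_jd\log g_j$ is an integer. Let $X'\subset\bar X$ be the complement of the other components. Then $L$ extends to an elementary connection $L'$ on $X'$.

Let $\bar Z$ range over $\bar X$ and the connected components of intersections of removable components. Put $Z=\bar Z\cap X'$, with inclusion $j:Z\to\bar Z$. By Gysin triangles, $\varphi_+L$ is built from the direct images in $T$ of the modules $M=j_+(L'|_Z)$.

We claim that $M$ is simple. Near a boundary point of $\bar Z$ we have $M=\mathcal O[1/t_1\cdots t_p]\,s$, with connection form $dW+\sum a_i\,d\log t_i$ plus a regular form. Here $W$ is either regular, in which case we put $e=0$, or a unit times $t^{-e}$. For each $i$, either $e_i>0$ or $a_i\notin\mathbb Z$.

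Consider the submodule generated by $t^bs$, for any $b\in\mathbb Z^p$.

* If $e_i>0$, then $t_i\partial_i(t^bs)$ is a unit times $t^{b-e}s$.
* If $e_i=0$, then $\partial_i(t^bs)\equiv(b_i+a_i)t_i^{-1}t^bs$ modulo $\mathcal O\,t^{b-e}s$.

By iteration, $t^bs$ generates $M$. So $M$ has no nonzero quotient supported on the boundary. It has no such submodule either, and $L'|_Z$ is simple. This proves the claim.

The same argument applies to the dual connection, so the dual of $M$ is $j_+(L'^\vee|_Z)$. Duality commutes with proper direct images. By the decomposition theorem, the geometric complexes are therefore generated by a set of simple modules whose duals are geometric. The category generated by a set of simple modules consists exactly of the complexes with composition factors in that set. ∎

### 4.2. Every formal multisum is geometric

Call $f\in\mathcal M_m$ *geometric* if $Df$ is a geometric holonomic module. The proof below uses the Mellin correspondence between difference modules and $D$-modules on tori; compare [LS].

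**Proposition 4.3.** *Every formal multisum is geometric.*

*Proof.* By Proposition 4.2, geometric modules are closed under subquotients and extensions. So the geometric elements form a $D$-submodule. They are also preserved by three operations.

* *External products.* The product $f(n)g(n')$ lies in a quotient of $Df\boxtimes Dg$.
* *Linear substitutions.* Let $\lambda:\mathbb Z^{m'}\to\mathbb Z^m$ be linear, with dual homomorphism $\pi:T\to T'$. The map $p\otimes g\mapsto p\cdot(g\circ\lambda)$ is $D_{T'}$-linear on $K[\theta']\otimes_{K[\theta]}Df=H^0\pi_+(Df)$. Its image contains $f\circ\lambda$.
* *Summation.* If $f$ can be summed over its last variable, so can every element of $Df$. Summation factors through $Df/(x_m-1)Df$, which is a cohomology module of the restriction to $x_m=1$.

Hence geometric elements are closed under pointwise products and affine substitutions as well. It remains to treat a set of functions whose affine substitutions generate the algebra of terms.

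The sequence $c^s$ is killed by $1-cx$, so it generates the direct image of a point. The sequence $s$ is $\theta$ applied to the constant sequence. The sequence $[s\ge0]$ has series $1/(1-x)$, so it lies in the image of the geometric module $K[x^{\pm1},(1-x)^{-1}]$. This covers $\mathcal P_m$.

In the general case, put $f(s)=[s\ge0](a)_s$ and $g(s)=[s\ge0]/(a)_s$. Then
$$(x^{-1}-\theta-a)f=x^{-1},\qquad(\theta+a-1-x)g=a-1 .$$
Modulo $K[x^{\pm1}]$, each of them generates a quotient of an elementary connection on $\mathbb G_m$. So both are geometric.

In the balanced case, we split (2) into binomials as in [Ga, Sec. 1.8]. Its numerator and denominator are each one factorial divided by a product of binomials. The two remaining factorials have arguments that differ by a constant, so their ratio is a constant times a binomial or its inverse. It therefore suffices to treat $[s,t\ge0]\binom{s+t}s^{\pm1}$.

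For the exponent $+1$ the series is $1/(1-x-y)$, which is geometric as above. For the exponent $-1$ it is $(\theta_x+\theta_y+1)b$, where $b(s,t)=[s,t\ge0]\,s!\,t!/(s+t+1)!$. The relations (1) give
$$(x+y-xy)\,b=h(x)+h(y),\qquad h(x)=\sum_{s\ge1}x^s/s .$$
Let $C$ be spanned by $(1,0)$ and $(-1,1)$. Let $U\subset\mathbb G_m^2$ be the complement of $(1-x)(1-y)(x+y-xy)=0$. By Lemma 3.2, $\mathcal M_C$ is an $\mathcal O(U)$-algebra. So $b$ lies in
$$\mathcal O(U)+\mathcal O(U)h(x)+\mathcal O(U)h(y).$$
This $D$-module is an iterated extension of quotients of $\mathcal O(U)$, so it is geometric. ∎

## 5. A vanishing theorem

For a holonomic complex $M$ and a $D$-module $V$ on $T$, put
$$\langle M,V\rangle=M^{\mathrm{right}}\otimes^{\mathbb L}_DV .$$
This is the de Rham complex of $M\otimes^{\mathbb L}_{\mathcal O}V$.

**Theorem 3.** *For every geometric complex $M$ and every pointed cone $C$, the complex $\langle M,\mathcal N_C\rangle$ is acyclic.*

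Testing a complex against series supported in cones is an idea from the theory of Novikov rings; see [HQ].

### 5.1. Reduction to a subvariety of a torus

We use a theorem of Luxton and Qu [LQ, Thm. 1.4]:

> *Every irreducible variety over $K$ has a dense open subset $X$ with the following properties. It is closed in the torus $T_X$ with character lattice $\mathcal O(X)^*/K^*$. For some fan $\Sigma_0$, its closure $\bar X$ in the toric variety $\mathbb P(\Sigma_0)$ is proper, and the multiplication map $T_X\times\bar X\to\mathbb P(\Sigma_0)$ is smooth.*

By Tevelev [Te, Prop. 2.5], these properties persist when the fan is refined.

Let $T_0$ denote the torus in Theorem 3. By stratification, it suffices to treat $M=\varphi_+L$, where $\varphi:X\to T_0$ with $X$ as above, and $L$ has the form (5) with $W$ zero or invertible.

Embed $X$ in $T=T_0\times\mathbb G_m\times T_X$ by $i=(\varphi,W,\text{inclusion})$. If $W=0$, omit the middle factor. Then $L$ is the restriction of $d+\omega$, where
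$$\omega=dW+\sum_ja_j\,d\log x_j$$
and $W$ is now zero or a monomial on $T$.

Let $\pi:T\to T_0$ be the projection. Slicing a formal multisum at the finitely many relevant values of the new exponents shows that $\pi^*\mathcal N_C=\mathcal N_{C\times0}$. Hence
$$\langle\varphi_+L,\mathcal N_C\rangle=\langle i_+L,\pi^*\mathcal N_C\rangle=\langle i_+L,\mathcal N_{C\times0}\rangle .$$
From now on we work on $T$, and call a cone $C$ *acyclic* if $\langle i_+L,\mathcal N_C\rangle$ is acyclic. We must show that all pointed cones are acyclic.

Let $C$ be pointed. For a finite family $g$ in $\mathcal M_C$ and a closed $1$-form $\eta$ over $\mathcal M_C$, let $\mathcal C(g,\eta)$ be the total de Rham complex, with connection $d+\eta$, of the Čech complex
$$\mathcal N_C\to\bigoplus_j\mathcal N_C[1/g_j]\to\bigoplus_{j<l}\mathcal N_C[1/g_jg_l]\to\cdots .$$
Up to quasi-isomorphism, it depends only on the ideal of $\mathcal M_C$ generated by $g$, and on $\eta$ modulo logarithmic differentials of units. The module $i_+\mathcal O_X$ is the local cohomology of $\mathcal O_T$ along $X$. So if $g$ generates the ideal of $X$, then
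$$\langle i_+L,\mathcal N_C\rangle\simeq\mathcal C(g,\omega). \tag{6}$$

### 5.2. A local model

The variety $X$ lies in a translate of a subtorus of $T$ that is isomorphic to $T_X$ and is a direct factor. So its multiplication map is smooth for $T$ as well.

Choose a smooth complete fan $\Sigma$ that contains a refinement of $\Sigma_0$, and such that the exponent of $W$ does not change sign on any cone. Smoothness of the multiplication map implies that $\bar X$ is smooth and transverse to all orbits. It may miss some of them.

Fix a nonzero cone $\tau\in\Sigma$, with relative interior $\tau^\circ$. In suitable monomial coordinates $x=(t,y)$, its chart has coordinate ring
$$S=K[t_1,\dots,t_p,y^{\pm1}],\qquad J=(t_1,\dots,t_p).$$
The exponents of the monomials in $J$ are positive on $\tau^\circ$. Either $W\in S$ or $W^{-1}\in J$.

Let $I\subset S$ be the ideal of $\bar X$, and let $I_0\subset K[y^{\pm1}]$ be the ideal of $Y=\bar X\cap\{t=0\}$. By transversality, $S/I$ is smooth over $K[t]$ along $Y$. Let $S^h\subset K[y^{\pm1}][[t]]$ be the henselization of $S$ along $J$.

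**Lemma 5.1.** *There is an automorphism $\Phi$ of $S^h$, with $\Phi(x_j)=x_j\gamma_j$ and $\gamma_j\in1+JS^h$, such that $\Phi(I_0)S^h=IS^h$. If $W^{-1}\in J$, we can also arrange that $\Phi(W)=W$.*

*Proof.* Any substitution of this shape extends to an automorphism of $S^h$. Indeed, it is the identity on $\{t=0\}$, it preserves the ideal of this locus, and it is étale along it by the Jacobian criterion.

If $Y$ is empty, both ideals are the unit ideal, and we take $\Phi=\mathrm{id}$. Otherwise $Y$ is smooth. By the lifting property of smooth algebras over henselian pairs [El], the identity of $\mathcal O(Y)$ lifts to a homomorphism $\mathcal O(Y)\to S^h/IS^h$. Lift the image of each $y_j$ to an element $y_j\gamma_j$ of $S^h$, and let $\Phi$ fix $t$.

Then $\Phi$ induces a $K[t]$-linear surjection $S^h/I_0S^h\to S^h/IS^h$, which is bijective modulo $J$. The target is flat over $K[t]$, so the kernel is zero modulo $J$. By Nakayama's lemma the kernel is zero.

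If $W^{-1}\in J$, then some $t_j$ occurs in $W$ with nonzero exponent. Multiply $\Phi(t_j)$ by a suitable root of $\Phi(W)/W\in1+JS^h$. This gives $\Phi(W)=W$ and does not change $\Phi(I_0)$. ∎

**Lemma 5.2.** *Every element of $JS^h$ lies in $\mathfrak mH_C$ for some cone $C$ generated by finitely many exponents of monomials in $J$.*

*Proof.* For such a cone we have $K[[C]]\subset K[y^{\pm1}][[t]]$, so the statement makes sense.

The element comes from an étale algebra $S[u_1,\dots,u_q]/(F_1,\dots,F_q)$ with invertible Jacobian, which equals $S/J$ modulo $J$. After translating $u$ and taking linear combinations of the equations, we have $u\equiv0$ modulo $J$, and the equations read
$$u=h+Q(u).$$
Here $h$ has entries in $J$, and $Q$ has entries in $J\cdot(u)+(u)^2$.

Put $u=h+\sum_lt_lw_l$, with new vector unknowns $w_l$. As a polynomial in $w$, the expression $Q(u)$ has coefficients in $J^2$. So it equals $\sum_lt_lG_l(w)$, where the $G_l$ have coefficients in $J$.

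Let $C$ contain the exponents of the $t_l$, of $h$, and of the coefficients of the $G_l$. By Hensel's lemma, the system $w_l=G_l(w)$ has a solution in $\mathfrak mH_C$. The resulting $u$ is the original one, by uniqueness in the $J$-adic completion.

The given element is a polynomial in $u$ over $S$ with constant term in $J$. So it is a polynomial in $w$ with coefficients in $J$. Enlarge $C$ to contain their exponents. ∎

**Proposition 5.3.** *There is a cone $C_\tau$, generated by vectors that are positive on $\tau^\circ$, with the following property. If $C\supset C_\tau$ and some $v\in\tau^\circ$ is positive on $C\setminus0$, then $C$ is acyclic.*

*Proof.* Take $\Phi$ from Lemma 5.1. Put $\omega_0=\omega-dW$ if $W\in J$, and $\omega_0=\omega$ otherwise. In every case
$$\Phi^*\omega_0-\omega=dh+\sum_ja_j\,d\log\gamma_j\qquad\text{with }h\in JS^h. \tag{7}$$
Indeed, $h=-W$ if $W\in J$, $h=\Phi(W)-W$ if $W$ is a monomial in $y$, and $h=0$ if $W^{-1}\in J$. In the balanced case all these forms are zero.

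Let $g$ generate $I$, and let $g_0$ generate $I_0$. Express the families $g$ and $\Phi(g_0)$ in terms of each other, with coefficients in $S^h=S+JS^h$. By Lemma 5.2, we can choose a full-dimensional cone $C_\tau$, generated by exponents of monomials in $J$, such that:

* these coefficients lie in $S+H_{C_\tau}$;
* $h$ lies in $\mathfrak mH_{C_\tau}$, and the units defining $\Phi$ and $\Phi^{-1}$ lie in $1+\mathfrak mH_{C_\tau}$;
* $C_\tau$ contains the exponent of $W^{-1}$ if $W^{-1}\in J$.

Let $C$ and $v$ be as in the statement. We may take $v$ integral. The ring $H_C[x^{\pm1}]$ is a localization of $H_C$, so it maps to $\mathcal M_C$. Hence $g$ and $\Phi(g_0)$ generate the same ideal of $\mathcal M_C$. By (7) and Corollary 3.4,
$$\mathcal C(g,\omega)\simeq\mathcal C(\Phi(g_0),\Phi^*\omega_0)\cong\mathcal C(g_0,\omega_0).$$

Consider the operator $\nabla_v=\theta_v+\omega_0(\theta_v)$. If $W^{-1}\in J$, it has the form treated in Lemma 2.4(b). Otherwise it has the form treated in Lemma 2.4(a). So it is bijective on $\mathcal N_C$.

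Since $v\in\tau$, this operator commutes with $K[y^{\pm1}]$, and in particular with $g_0$. It is therefore bijective on every term of the Čech complex of $g_0$.

The de Rham complex of each such term is the Koszul complex of the commuting operators $\theta_j+\omega_0(\theta_j)$. Their linear combination $\nabla_v$ is invertible, so this Koszul complex is acyclic. Hence $\mathcal C(g_0,\omega_0)$ is acyclic, and (6) finishes the proof. ∎

### 5.3. Proof of Theorem 3

The zero cone is acyclic by Lemma 2.3(a). For a nonzero pointed cone $C$, let $O(C)$ be the set of linear forms that are positive on $C\setminus0$. This is the interior of the dual cone $C^\vee$. It is nonempty and convex, and it does not contain $0$.

We argue by induction on the number of $\tau\in\Sigma$ such that $\tau^\circ$ meets $O(C)$. Choose such a $\tau$ of least dimension, and choose $v\in\tau^\circ\cap O(C)$. Put $C_1=C+C_\tau$. Then $v$ is positive on $C_1\setminus0$, so $C_1$ is acyclic by Proposition 5.3.

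The convex set $O(C)\cap\operatorname{span}\tau$ meets $\tau^\circ$. By minimality it misses the boundary of $\tau$, so it lies in $\tau^\circ$. Taking closures gives $C^\vee\cap\operatorname{span}\tau\subset\tau$. Taking duals gives $C_\tau\subset\tau^\vee\subset C+\tau^\perp$. Hence
$$C+\tau^\perp=C_1+\tau^\perp. \tag{8}$$

Let $B$ be either $C$ or $C_1$, and let $e_1,\dots,e_q$ be a lattice basis of $\tau^\perp$. Consider the cones
$$B+\sigma_1+\dots+\sigma_q,\qquad\sigma_j\in\{0,\ \mathbb R_+e_j,\ \mathbb R_-e_j,\ \mathbb Re_j\},$$
in which at least one $\sigma_j$ is a half-line. We claim that they are all acyclic.

Suppose first that no $\sigma_j$ is a line. The cone is then pointed, because $v$ is positive on $B\setminus0$ and zero on the pointed cone $\sum\sigma_j$. Its set $O$ is contained in $O(C)$ and misses $\tau^\circ$. So it is acyclic by the induction hypothesis. The full claim follows from (4), by induction on the number of lines.

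Now apply (4) to the cone $B+\mathbb Re_1+\dots+\mathbb Re_{j-1}$ and the vector $e_j$. The two middle terms are acyclic by the claim. So this cone is acyclic if and only if $B+\mathbb Re_1+\dots+\mathbb Re_j$ is acyclic.

It follows that $B$ is acyclic if and only if $B+\tau^\perp$ is. Since $C_1$ is acyclic, (8) shows that $C$ is acyclic. ∎

## 6. Proof of Theorems 1 and 2

Let $f\in\mathcal N_m$. We must show that $f=0$. By cutting $\mathbb Z^m$ into orthants, we may assume that $f\in\mathcal N_C$ with $C$ pointed.

By Proposition 4.3, the submodule $M=Df\subset\mathcal N_C$ is holonomic and geometric. By Proposition 4.2, its dual $\mathbb DM$ is geometric. Since $M$ has a finite resolution by finitely generated projective $D$-modules, we have, up to a shift,
$$\mathrm{RHom}_D(M,\mathcal N_C)\simeq\mathrm{RHom}_D(M,D)\otimes_D^{\mathbb L}\mathcal N_C\simeq\langle\mathbb DM,\mathcal N_C\rangle .$$
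This complex is acyclic by Theorem 3. So the inclusion $M\to\mathcal N_C$ is the zero map, and $f=0$.

Thus a summable term $F$ whose sum vanishes has class zero in $\varinjlim_s\mathcal M_{m,s}$. It therefore has class zero in some $\mathcal M_{m,s}$, which is Equation (3). The general case gives Theorem 1, and the balanced case gives Theorem 2. ∎
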